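# The minimum number of Hamilton cycles in a Dirac graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bondy asked how many Hamilton cycles an $n$-vertex graph of minimum degree at least $n/2$ must contain. Cuckler and Kahn determined the answer up to a factor $e^{o(n)}$. We determine it exactly for all sufficiently large $n$, by finding the unique extremal graph. The minimum is smaller than the expected count in $G(n,1/2)$ by a factor of order $\sqrt n$.

## 1. Introduction

A *Dirac graph* is a graph on $n\ge3$ vertices with minimum degree $\delta\ge n/2$. Let $H(G)$ be the number of Hamilton cycles of $G$. Dirac's theorem says that $H(G)\ge1$ for such graphs, and Bondy [1] asked for the minimum of $H(G)$.

Sárközy, Selkow and Szemerédi [13] proved $H(G)\ge c^n n!$. Cuckler and Kahn [2] proved
$$H(G)\ge e^{-o(n)}(\delta/n)^n\,n!,$$
which has the correct exponential rate. This is the best bound I know of; see the recent accounts in [7, 9]. It does not determine the minimum to within a polynomial factor, or distinguish among random graphs, complete bipartite graphs and pairs of joined cliques.

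Write $n=2m+\nu$ with $\nu\in\{0,1\}$. To define $G_n$, start with disjoint cliques $A,B$ of order $m$.

* If $n$ is even, join them by a perfect matching.
* If $n$ is odd, add a vertex $w$ adjacent to $p=\lfloor m/2\rfloor+1$ vertices of each clique. Match its neighbours in $A$ to its neighbours in $B$. Join the other $2(m-p)$ vertices by a single cycle alternating between $A$ and $B$.

Put
$$T=(\lfloor n/2\rfloor-1)!\,(\lceil n/2\rceil-1)!\sim\sqrt{8\pi/n}\;(n-1)!/2^n,$$
and let $I_0,I_1$ be the modified Bessel functions.

**Theorem 1.** *For all sufficiently large $n$, the graph $G_n$ is the unique $n$-vertex Dirac graph with the fewest Hamilton cycles. Moreover $H(G_n)=(h_\nu+o(1))T$, where*
$$h_0=\tfrac12I_1(2)=0.7953\ldots,\qquad h_1=\tfrac38\big(I_0(3)+I_1(3)\big)=3.3128\ldots.$$

For example, by (8) below, the minimum for large $n=2m$ is
$$\sum_{1\le k\le m/2}\binom m{2k}(2k-1)!\left(\frac{(m-k-1)!}{(k-1)!}\right)^2 .$$

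We also remove the $e^{-o(n)}$ loss for every minimum degree. Put $E=(\delta/n)^n(n-1)!$.

**Theorem 2.** *There is an absolute constant $c>0$ such that every Dirac graph satisfies $H(G)\ge cE/\sqrt n$. If $\delta\ge(1/2+\varepsilon)n$, then $H(G)\ge c_\varepsilon E$ for some $c_\varepsilon>0$.*

**Method.** Yuster [15] studied the maximum of $H$ at a given density. He showed that arranging edges in blocks correlates consecutive steps of a cycle, and can raise the count above its random expectation by an unbounded factor. For graphs he gains $\sqrt n$ from a split into two blocks, counting with the van der Waerden inequality.

A similar two-block gain appears in the minimum problem. Suppose two dense halves are joined by $\chi n$ edges. In the critical range, applying the van der Waerden inequality to each half gains $\sqrt{n/\chi}$, while the narrow cut costs a factor $\chi/n$. The net factor $\sqrt{\chi/n}$ forces $\chi=O(1)$ in a minimiser (Section 3). Sections 4 and 5 solve that case asymptotically. Section 6 finds the exact structure by computing the correlations between consecutive edges.

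**Conventions and tools.** We work with sequences of graphs with $n\to\infty$ and pass to subsequences freely, so the threshold in Theorem 1 is not explicit. The symbols $\lesssim,\gtrsim,\asymp$ hide positive constants. We use three classical theorems.

* **Van der Waerden inequality** [5]. A doubly stochastic matrix of order $N$ has permanent at least $N!/N^N$.
* **Sinkhorn–Knopp** [14]. Let $D\ne0$ be a nonnegative square matrix in which every positive entry occurs in a positive term of the permanent. Then $D$ has a unique doubly stochastic scaling $(u_iv_jD_{ij})$ with $u,v>0$. If $D$ is symmetric, uniqueness lets us take $u=v$.
* **Heilmann–Lieb** [8]. A matching generating polynomial with nonnegative edge weights has only real roots. Thus the size of the corresponding random matching is a sum of independent Bernoulli variables.

## 2. Robust matrices

Call an $N\times N$ zero-one matrix *$c$-robust* if, for some $a>c$:

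* every row and column has at least $aN$ ones;
* every submatrix with at least $(a-c)N$ rows and at least $(a-c)N$ columns has at least $cN^2$ ones.

Permuting columns preserves this property. Deleting $s\le cN/10$ rows and $s$ columns leaves a $c/2$-robust matrix.

Write $D^{I,J}$ for $D$ with rows $I$ and columns $J$ deleted. Write $\operatorname{cyc}D$ for the part of $\operatorname{per}D$ coming from permutations with one cycle.

**Lemma 3.** *Let $D$ be $c$-robust, with $c$ fixed and $N$ large.*

1. *$\operatorname{per}D>0$, and $\operatorname{per}D^{i,j}\asymp\operatorname{per}D/N$ for all $i,j$.*
2. *The doubly stochastic scaling $P=(u_iv_jD_{ij})$ has $u_iv_j\asymp1/N$ for all $i,j$. The matrix $P_0=P-\mathbf 1\mathbf 1^{\mathsf T}/N$ has operator norm at most $1-\gamma$, where $\gamma=\gamma(c)>0$.*
3. *$\operatorname{cyc}D\gtrsim\operatorname{per}D/N$.*
4. *Suppose $Q=(g_ih_jD_{ij})$ with $g,h>0$, all $g_ih_j\asymp1/N$, and all row and column sums $1+O(N^{-1/2})$. Then $\operatorname{per}Q\gtrsim\sqrt N\exp(\sum Q_{ij}-2N)$.*

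Divoux and Wang [4] use scaling and identity (3) below to prove an estimate like part 3 for tournaments. We replace their permanent asymptotics by an entropy argument in the style of [3, 12].

*Proof of 1.* If $\operatorname{per}D=0$, Hall's theorem gives a zero submatrix whose dimensions sum to more than $N$. Both dimensions are at most $(1-a)N$, so both exceed $aN$. This contradicts robustness.

Take a matching missing only row $i$ and column $j$. Apply robustness to the rows matched to neighbours of $i$ and the columns matched to neighbours of $j$. This gives at least $cN^2-N$ augmenting paths of length five. Each perfect matching arises at most $N$ times, since the middle edge determines the path. Thus $\operatorname{per}D^{i,j}\lesssim\operatorname{per}D/N$. Applying this bound inside $D^{i,j}$ gives the converse:
$$\operatorname{per}D\le\operatorname{per}D^{i,j}+\sum_{i'\ne i,\ j'\ne j}\operatorname{per}D^{ii',jj'}\lesssim N\operatorname{per}D^{i,j}.$$

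*Proof of 2.* The scaling exists by part 1. Let $u_*=\max u_i$ and $v_*=\max v_j$. The row attaining $u_*$ shows that at least $(a-c/2)N$ columns have $v_j\le2/(cNu_*)$. Rows with $u_i\le c^2u_*/4$ give these columns total mass at most $cN/2$. So at least $(a-c)N$ rows have $u_i>c^2u_*/4$, and the same holds for columns.

Robustness for these rows and columns gives $N\gtrsim N^2u_*v_*$. Also $u_i\ge1/(Nv_*)$ and $v_j\ge1/(Nu_*)$. Hence $u_iv_j\asymp1/N$.

By robustness again, every entry of the doubly stochastic matrix $PP^{\mathsf T}P$ is $\gtrsim1/N$. Its norm on $\mathbf 1^\perp$, which is $\|P_0\|^3$, is therefore bounded away from $1$.

*Proof of 3.* For $U=(I,J)$ with $|I|=|J|\le cN/10$, set
$$r_U(i,j)=\operatorname{per}P^{U+(i,j)}/\operatorname{per}P^U .$$
Parts 1 and 2 give $r_U\asymp1$. For larger $I$ we have $\operatorname{per}P^U\le1\le e^N\operatorname{per}P$. So for a constant $K$ and all $U$,
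$$\operatorname{per}P^U\le K^{|I|}\operatorname{per}P.\tag{1}$$
We claim that $r_U(i,j)=1+o(1)$ uniformly when $|I|$ is bounded.

Choose a perfect matching $\sigma$ of $P^U$ with probability proportional to its weight. Its marginals are $q_{ij}=P_{ij}r_U(i,j)=O(1/N)$. Reveal the rows in random order. The conditional entropy of $\sigma(i)$ is at most
$$\mathbb E\log\Big(q_{i\sigma(i)}^{-1}\sum_{j\text{ still available}}q_{ij}\Big).$$
Given $\sigma$, and given that $t$ rows follow $i$, the inner sum has mean at most $(t+O(1))/N$. By Jensen's inequality, $\sigma$ has entropy at most $-\sum q_{ij}\log q_{ij}-N+O(\log N)$.

This entropy equals $\log\operatorname{per}P^U-\sum q_{ij}\log P_{ij}$, and $\operatorname{per}P^U\gtrsim e^{-N}$. Hence $\sum q_{ij}\log r_U(i,j)\le O(\log N)$. The total masses of $q$ and $P^U$ differ by $O(1)$, and $r\log r-r+1\gtrsim(r-1)^2$ for bounded $r$. So
$$\sum_{i,j}P_{ij}(r_U(i,j)-1)^2=O(\log N).\tag{2}$$

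Now fix $j$. Put $\phi_i=r_U(i,j)$, with $\phi_i=1$ for $i\in I$. Whenever the terms are defined,
$$\phi_i\,r_{U+(i,j)}(i',j')=\phi_{i'}\,r_{U+(i',j)}(i,j').$$
Applying (2) to these minors, and using $P_{ij'}=O(1/N)$, gives
$$\sum_{i,i',j'}P_{ij'}P_{i'j'}(\phi_i-\phi_{i'})^2=O(\log N).$$
Terms involving deleted indices contribute only $O(1)$ here. By part 2, $\|\phi-\bar\phi\mathbf 1\|_2^2=O(\log N)$, where $\bar\phi$ is the mean. Laplace expansion gives $\sum_{i\notin I}P_{ij}\phi_i=1$, so $\bar\phi=1+o(1)$.

Thus, for every $j$, we have $r_U(i,j)=1+o(1)$ for all but $o(N)$ rows $i$. The same holds with rows and columns exchanged. For any $i_0,j_0$,
$$r_U(i_0,j_0)\,r_{U+(i_0,j_0)}(i,j)=r_U(i_0,j)\,r_{U+(i_0,j)}(i,j_0).$$
For most $(i,j)$ the last three factors are $1+o(1)$. This proves the claim.

Next we use a known identity for principal submatrices (see [4, 6]):
$$N\operatorname{cyc}P=\sum_{S\subseteq[N]}(-1)^{|S|-1}|S|\det P[S]\,\operatorname{per}P^{S,S}.\tag{3}$$
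Indeed, a permutation has coefficient $-\sum_S|S|(-1)^{\#\text{cycles in }S}$ on the right, where $S$ runs over unions of its cycles. This is $N$ for one cycle and $0$ otherwise.

Hadamard's inequality gives $\sum_{|S|=s}|\det P[S]|\le(C/\sqrt s)^s$. By (1), the claim and dominated convergence,
$$\frac{N\operatorname{cyc}P}{\operatorname{per}P}=-\frac{d}{dt}\det(I-tP)\Big|_{t=1}+o(1)=\det(I-P_0)+o(1).$$
Finally, $\log\det(I-P_0)=-\sum_k\operatorname{tr}(P_0^k)/k=O(1)$. This holds because $\operatorname{tr}P_0$ and $\|P_0\|_F$ are bounded and $|\operatorname{tr}P_0^k|\le\|P_0\|_F^2(1-\gamma)^{k-2}$ for $k\ge2$. Scaling preserves $\operatorname{cyc}/\operatorname{per}$, so part 3 follows.

*Proof of 4.* Write $P_{ij}=Q_{ij}e^{a_i+b_j}$ with $\sum a_i=\sum b_j$. By part 2, $a_i+b_j=O(1)$ and
$$\sum Q_{ij}(a_i+b_j)^2\gtrsim\sum P_{ij}(a_i+b_j)^2\ge\gamma(\|a\|^2+\|b\|^2).$$
For bounded $y$ we have $e^y\ge1+y+c'y^2$. The row-sum and column-sum vectors of $Q$ are within Euclidean distance $O(1)$ of $\mathbf 1$. Hence
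$$N=\sum P_{ij}\ge\sum Q_{ij}+\sum a_i+\sum b_j-O(\|a\|+\|b\|)+c''(\|a\|^2+\|b\|^2).$$
So $\sum a_i+\sum b_j\le N-\sum Q_{ij}+O(1)$. Now apply the van der Waerden inequality to $P$. ∎

## 3. Reduction to a cut with $O(n)$ edges

A *two-clique partition* is a partition $V(G)=A\cup B$ in which:

* both parts have size $n/2+o(n)$;
* $e(A,B)=o(n^2)$;
* every vertex has at least $n/5$ neighbours in its own part.

In a Dirac graph, each part then misses only $o(n^2)$ edges. Put $\chi=e(A,B)/n$.

**Proposition 4.** *Every sequence of Dirac graphs has a subsequence along which either $H(G)\gtrsim E$ or $G$ has a two-clique partition. In the latter case, if $\chi\to\infty$, then $H(G)\sqrt n/E\to\infty$.*

### 3.1 Cycle covers

A *cycle cover* is a permutation sending each vertex to a neighbour, viewed as a set of arcs. Their number $\operatorname{per}G$ is the permanent of the adjacency matrix. Exactly $2H(G)$ of them have one cycle.

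Let $D$ be symmetric and entrywise at least the adjacency matrix, and suppose $(u_iu_jD_{ij})$ is doubly stochastic. Let $g$ be the geometric mean of the $\delta$ smallest $u_i$. By the AM–GM inequality, $1/u_i\ge\delta g$ for all $i$. Thus $g\le\delta^{-1/2}$, and
$$\prod u_i\le g^\delta(\delta g)^{-(n-\delta)}\le\delta^{-n/2}.\tag{4}$$
This is a dual form of the entropy bound in [2]. Add $\varepsilon$ to every entry of the adjacency matrix, apply (4) and the van der Waerden inequality, and let $\varepsilon\to0$. We obtain
$$\operatorname{per}G\ge nE.\tag{5}$$

### 3.2 Three cases

The following trichotomy is standard; compare [10].

If the adjacency matrix is $c$-robust for a fixed $c$ along a subsequence, then Lemma 3 and (5) give $H(G)\gtrsim E$. Otherwise there are sets $S,S'$ of size at least $n/2-o(n)$ with $o(n^2)$ adjacent pairs in $S\times S'$.

If $|S\cap S'|=o(n)$, we get an almost balanced partition with $o(n^2)$ crossing edges. Moving the $o(n)$ vertices with more than $n/4$ neighbours on the other side gives a two-clique partition.

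Otherwise we may assume $|S\cap S'|\gtrsim n$. Some vertex of $S\cap S'$ has $o(n)$ neighbours in $S\cup S'$, so $|S\cup S'|\le n/2+o(n)$. Hence $A=S\cap S'$ has size $n/2+o(n)$ and spans $o(n^2)$ edges. Call this the *bipartite case*. Here $\delta=n/2+o(n)$, and only $o(n^2)$ edges between $A$ and $B=V\setminus A$ are missing.

In the bipartite case, delete edges until every edge has an end of degree exactly $\delta$, keeping the minimum degree. Summing degrees inside $B$ over such ends gives $e(B)=o(n^2)$. Move the $o(n)$ vertices with more than $n/4$ neighbours in their own part, and label the parts so that $d=|A|-|B|\ge0$. While $d\ge2$ and some vertex of $A$ has more than $n/100$ neighbours in $A$, move it to $B$. At the end:

* $0\le d=o(n)$;
* every vertex has at least $n/100-o(n)$ neighbours across;
* either $d\le1$, or $G[A]$ has maximum degree at most $n/100$.

### 3.3 Exceptional arcs

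We treat the two remaining cases together. For a two-clique partition, the *exceptional arcs* go from $A$ to $B$ (type 1) or from $B$ to $A$ (type 2), and we set $d=0$. In the bipartite case they lie inside $A$ (type 1) or inside $B$ (type 2). There are $o(n^2)$ exceptional arcs.

The exceptional arcs of a cycle cover form a set $F=F_1\cup F_2$ with distinct tails, distinct heads, and $|F_1|-|F_2|=d$. Let $\mathcal F$ consist of all sets with these properties and $|F|\le n/1000$. Let $\Omega(F)$ count the covers with exceptional set $F$.

With $s=\lceil n/1000\rceil$, at most $\binom{o(n^2)}{s}n^{n-s}=o(\operatorname{per}G)$ covers have $s$ or more exceptional arcs. So $\sum_{\mathcal F}\Omega(F)\sim\operatorname{per}G$.

For $F\in\mathcal F$, the number $\Omega(F)$ is the product of the permanents of two square blocks. Each block has $o(n^2)$ zeros and line sums at least $n/200$, so it is $10^{-6}$-robust. Passing to common minors, Lemma 3 gives
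$$\Omega(F')\asymp n^{|F|-|F'|}\Omega(F)\qquad\text{if }F,F'\in\mathcal F,\ |F\triangle F'|=O(1).\tag{6}$$

**Claim.** *The sets $F\in\mathcal F$ containing a directed cycle have total weight $o(\operatorname{per}G)$.*

For each such $F$, fix an arc $e$ on a cycle. Given $F-e$, there are at most $|F|$ possibilities for $e$, since it closes a nontrivial path.

Suppose at least $|F|/3$ arcs of $F$ have the type opposite to $e$. Delete $e$ and any one of them. Each resulting set arises in at most $o(n^2)|F|$ ways. By (6), these $F$ have total weight $o(\operatorname{per}G)$.

Otherwise we are in the bipartite case, $e$ has type 1, and $2\le|F_1|<2d$. So $d\ge2$. Each vertex of $A$ has at least $d/2$ neighbours in $A$, so there are at least $dn/4$ arcs of type 1. At most $4dn/100$ of them share a tail or a head with an arc of $F$. Replace $e$ by any of the others. There are at least $dn/5$ choices, and each result arises in $O(d^2)$ ways. By (6), these $F$ have total weight $O(d/n)\operatorname{per}G$. This proves the claim.

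In the bipartite case, take an acyclic $F$ and any perfect matching in the block from $A$ to $B$. Together they form disjoint paths from $A$ to $B$ covering all vertices. Identify the rows and columns of the other block along these paths. By Lemma 3, a fraction $\gtrsim1/n$ of its perfect matchings close a Hamilton cycle. Hence $H(G)\gtrsim\operatorname{per}G/n\ge E$.

### 3.4 The cost of a narrow cut

Now take a two-clique partition with $\chi\to\infty$. We prove
$$H(G)\gtrsim\chi n^{-2}\operatorname{per}G.\tag{7}$$

An acyclic $F$ splits $V$ into directed paths, some of them single vertices. Let $k=k(F)$ of the paths go from $A$ to $B$. Equally many go from $B$ to $A$. Suppose $k\ge1$.

A bijection between these two families, together with the paths from $A$ to $A$, identifies the rows and columns of the $A$-block. For each bijection, a fraction $\gtrsim1/n$ of the block's matchings are cyclic. A matching that creates no cycle with $F$ is cyclic for a fraction $1/k$ of the bijections, and any other matching is cyclic for none. So a fraction $\gtrsim k/n$ of the matchings create no cycle.

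Each such matching leaves only paths from $B$ to $B$. Applying Lemma 3 to the $B$-block gives
$$H(G)\gtrsim n^{-2}\sum_{F\text{ acyclic}}k(F)\Omega(F).$$

Let $\Omega_j$ be the total weight of sets with $|F_1|=j$. If $j\le\chi/100$, most crossing edges avoid all vertices of $F$. Adding one such arc in each direction gives $(j+1)^2\Omega_{j+1}\gtrsim\chi^2\Omega_j$. So there is a constant $c>0$ with $\Omega_{j+1}\ge2\Omega_j$ for $j\le2c\chi$. Consequently, almost all the weight lies on acyclic sets with $|F_1|\ge c\chi$.

Take such an $F$ and any edge $ab$ with $a\in A$, $b\in B$. Delete the $r\le4$ arcs meeting $a$ or $b$, and add $a\to b$. Restore balance by deleting $t\le5$ other arcs, which can be done in $\gtrsim\chi^t$ ways. The result $F'\in\mathcal F$ is acyclic and has $a\to b$ as a component.

Given $F'$, $ab$, $r$ and $t$, there are $O(n^r(\chi n)^t)$ possibilities for $F$. By (6), $\Omega(F)\asymp n^{1-r-t}\Omega(F')$. Counting each operation with weight $\chi^{-t}\Omega(F)$ gives
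$$\chi n\operatorname{per}G\lesssim n\sum_{F'\text{ acyclic}}k(F')\Omega(F').$$
This proves (7).

If $\chi/\sqrt n\to\infty$, then (5) and (7) prove Proposition 4. We may therefore assume $\chi=O(\sqrt n)$.

### 3.5 The two-block gain

Every arc lies in a cycle cover, by Lemma 3 applied to the blocks (use a crossing edge as a 2-cycle). So the adjacency matrix has a symmetric doubly stochastic scaling $P$, with factors $u_i$.

The proof that $u_iu_j\asymp1/n$ in Lemma 3 still applies. The sets of large rows and large columns now coincide, and every set of $0.49n$ vertices spans $\gtrsim n^2$ edges.

Let $p_v$ be the $P$-mass of the crossing edges at $v$. Then $1-p_v\gtrsim1$, and
$$X:=\sum_{v\in A}p_v=\sum_{v\in B}p_v\asymp\chi.$$
For a matching $M$ of crossing edges, define
$$\omega(M)=\prod_{e\in M}P_e\prod_{v\notin V(M)}(1-p_v),\qquad Z_k=\sum_{|M|=k}\omega(M),\qquad Z=\sum_kZ_k.$$

We first show $Z\ge e^{-X}$, a weak form of the Bethe bound [11]. By continuity, assume the crossing weights are rational. Take $L$ disjoint copies of the weighted crossing graph, with $LX$ an integer, and let the copies of $A$ index rows. Add $r=L(|A|-X)$ columns, each with entry $(1-p_v)/r$ in row $v$. Similarly add $s=L(|B|-X)$ rows, with zeros in the new corner.

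This matrix is doubly stochastic of order $r+s+LX$, so
$$Z^L\,\frac{r!}{r^r}\,\frac{s!}{s^s}\ge e^{-r-s-LX}.$$
Taking $L$th roots and letting $L\to\infty$ gives $Z\ge e^{-X}$.

Under the distribution $\omega/Z$, an edge $e$ has probability $O(P_e)$. So $|M|$ has mean $O(\chi)$, and by Heilmann–Lieb it has variance $O(\chi)$. The Chebyshev and Cauchy–Schwarz inequalities give, for a constant $C$,
$$\sum_{k\le C\sqrt n}Z_k^2\gtrsim e^{-2X}/\sqrt\chi .$$

Take matchings $M,M'$ of the same size $k\le C\sqrt n$. Direct $M$ from $A$ to $B$ and $M'$ from $B$ to $A$. Put $\xi_v=\mathbf 1_{v\notin V(M)}/(1-p_v)$, and define $\xi'$ from $M'$ in the same way. Both $\xi-\mathbf 1$ and $\xi'-\mathbf 1$ have $\ell^1$-norm $O(\sqrt n)$.

Let $Q^A=(\xi_iP_{ij}\xi'_j)$ on the remaining $A$-block, which has order $N=|A|-k$. Its line sums are $1+O(n^{-1/2})$. Its entries sum to
$$2N-(|A|-X)+\sum_{i,j\in A}P_{ij}(\xi_i-1)(\xi_j'-1)=2N-|A|+X+O(1).$$
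Part 4 of Lemma 3 gives $\operatorname{per}Q^A\gtrsim\sqrt n\,e^{X-|A|}$, and likewise for $B$.

The covers with these crossing arcs contribute $\omega(M)\omega(M')\operatorname{per}Q^A\operatorname{per}Q^B$ to $\operatorname{per}P$. Summing gives $\operatorname{per}P\gtrsim ne^{-n}/\sqrt\chi$. By (4), $\operatorname{per}G\ge\delta^n\operatorname{per}P$. Now (7) yields $H(G)\gtrsim E\sqrt{\chi/n}$, which proves Proposition 4. ∎

## 4. Counting when the cut has $O(n)$ edges

### 4.1 An exact formula

Consider a graph on $A'\cup B'\cup W$ in which $A'$ and $B'$ are cliques. Edges outside the two cliques are *special*. A linear forest $S$, viewed as an edge set, is *admissible* if every vertex of $W$ has degree two in it. A *bridge* is a component of $S$ with one end in each clique. Put
$$a=|A'|-\tfrac12\sum_{v\in A'}\deg_Sv,\qquad b=|B'|-\tfrac12\sum_{v\in B'}\deg_Sv .$$
Then $a+b=n-|S|$. In every application below, $a,b\gtrsim n$.

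Suppose $S$ has $2k$ bridges and $i$ other components. The number of ways to complete $S$ to a Hamilton cycle using clique edges is
$$2^i\,\frac k2\binom{2k}k\,(a-1)!\,(b-1)!.\tag{8}$$
There is no completion if the number of bridges is odd or zero.

To prove (8), note that there are $(2k-1)!$ ways to pair the bridge ends within each clique so as to form one cycle. Orient and contract the other components. The $a-k$ remaining objects in $A'$ can be arranged along the $k$ connecting paths in $(a-1)!/(k-1)!$ ways, and similarly in $B'$.

Adding an edge inside $A'$ to $S$ lowers $a$ by one, does not raise $k$, and raises $i$ by at most one. So it multiplies the count by at most $2/(a-1)$, with equality if the edge is disjoint from $S$. We call this, and its analogue for $B'$, the *contraction rule*.

Define a linear functional on power series in $t$ by $\Lambda_0(t^{2k})=\frac k2\binom{2k}k$ and $\Lambda_0(t^{2k+1})=0$. Then
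$$\Lambda_0(t^je^{xt})=\tfrac12\psi^{(j)}(x),\qquad \psi(x)=\sum_{k\ge1}\frac{x^{2k}}{k!\,(k-1)!}=xI_1(2x).$$
At $x=3/2$, writing $I_j$ for $I_j(3)$,
$$(\psi,\psi',\psi'',\psi''',\psi'''')=\big(\tfrac32I_1,\ 3I_0,\ 2I_0+6I_1,\ 12I_0+4I_1,\ 16I_0+\tfrac{64}3I_1\big).\tag{9}$$

### 4.2 A lower bound

Let $G$ be a Dirac graph with a two-clique partition and $\chi=O(1)$. Summing degrees shows that $|A|$, $|B|$ and $\delta$ are all $m+O(1)$, and that the parts miss $O(m)$ edges.

Let $d_1\ge d_2\ge\cdots$ be the degrees in the graph formed by the crossing edges and these missing edges. Since $\sum d_j=O(m)$ and the harmonic series diverges, some $j\le\log n$ has $jd_j=o(m)$. Let $W$ consist of the first $j-1$ vertices, and put $A'=A\setminus W$ and $B'=B\setminus W$. Define parameters as follows:

* there are $xm$ edges between $A'$ and $B'$;
* there are $y_Am$ non-edges in $A'$ and $y_Bm$ in $B'$, and $y=y_A+y_B$;
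* a vertex $w\in W$ has $\alpha_wm$ neighbours in $A'$ and $\beta_wm$ in $B'$.

Then $x$, $y$ and $\sum_w\min(\alpha_w,\beta_w)$ are bounded, and $\max(\alpha_w,\beta_w)\ge1/3$. We claim that
$$\frac{H(G)}T\ge e^{-2y}\,\Lambda_0\Big(e^{xt}\prod_{w\in W}(\alpha_w^2+\beta_w^2+\alpha_w\beta_wt)\Big)-o(1).\tag{10}$$

Call an admissible $S$ *clean* if each component is either an $A'B'$ edge or a two-edge path centred in $W$. Fix $k$, and count the clean forests with $2k$ bridges with weight $2^im^{-|S|}$. The total is the coefficient of $t^{2k}$ in the series in (10), up to $o(1)$. Indeed, choices in which two bridges overlap have weight $o(1)$. Each remaining $w$ then has $(1-O(\log n/m))(\alpha_w^2+\beta_w^2)m^2$ ordered pairs of unused neighbours lying on a common side.

For these forests $a,b=m+O(\log n)$, so $(a-1)!(b-1)!\sim Tm^{-|S|}$.

Fill in the cliques and choose a uniform completion of $S$. Since $jd_j=o(m)$, for fixed $\ell$ all but $o(m^\ell)$ of the $\ell$-tuples of non-edges are disjoint from each other and from $S$. By the contraction rule, the number of non-edges used has $\ell$th factorial moment $(2y)^\ell+o(1)$. So the completion lies in $G$ with probability $e^{-2y}+o(1)$.

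Sum over $k\le K$ and let $K\to\infty$. The series is bounded at $t=3$, so its tails contribute uniformly little. This proves (10).

### 4.3 Near-extremal graphs

Call a sequence of graphs *near-extremal* if:

* the vertex set is $A\cup B$ with $|A|=|B|=m$, plus one vertex $w$ if $\nu=1$;
* there are $(1+\nu/2+o(1))m$ edges between $A$ and $B$ (*cross edges*), and each vertex meets $o(m)$ of them;
* $w$, if present, has $(1/2+o(1))m$ neighbours in each part.

Put $\eta=(2+t)/4$. Let $\kappa_0=I_0(2)$ and $\kappa_1=I_0(3)+\frac34I_1(3)$. These are $2.27\ldots$ and $7.84\ldots$, so $2h_\nu<\kappa_\nu<4h_\nu$.

**Lemma 5.** *Let $G$ be near-extremal, with $A$ and $B$ cliques. Then $H(G)=(h_\nu+o(1))T$. The number of Hamilton cycles through a given edge, divided by $T/m$, is $\kappa_\nu+o(1)$ for a cross edge, $2h_\nu+o(1)$ for an edge at $w$, and at most $2h_\nu+o(1)$ for a clique edge.*

*Proof.* An admissible set of special edges has size $s\le1.6m$, so $a,b\ge m/5$ and (8) is at most $T(C/m)^s$. There are at most $(Cm)^s/s!$ such sets. At most $(Cm)^{s-1}/(s-1)!$ of them contain a given special edge. So it suffices to consider bounded $s$, where unclean sets are negligible.

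The count in Section 4.2 now gives $H(G)/T\to\Lambda_0(\eta^\nu e^{(1+\nu/2)t})=h_\nu$. Prescribing a cross edge multiplies the series by $t/m$, which gives $\kappa_\nu$. Prescribing an edge at $w$ replaces $\eta$ by $(1+t/2)/m=2\eta/m$. The last assertion follows from the contraction rule. ∎

In particular, $H(G_n)=(h_\nu+o(1))T$.

## 5. Optimising the lower bound

Return to Section 4.2. For $w\in W$, suppressing subscripts, put
$$\tau=\alpha+\beta-1,\qquad u=1-|\alpha-\beta|,\qquad q=\frac{4\alpha\beta}{(1+\tau)^2},\qquad\rho=(1+\tau)^2e^{-\tau}.$$
Let $s=\sum\tau_w$ and $\lambda=4x$. Averaging degrees over $A'$ and over $B'$ gives
$$x+\sum\alpha_w-a_0\ge2y_A-o(1),\qquad x+\sum\beta_w-b_0\ge2y_B-o(1),$$
where $a_0=m+\nu+1-|A'|$ and $b_0=m+\nu+1-|B'|$. Since $a_0+b_0=|W|+2+\nu$, adding gives
$$2y\le2x+s-2-\nu+o(1).\tag{11}$$

Both left sides above are at least $-o(1)$, so their sum is at least the absolute value of their difference, up to $o(1)$. If $\nu=1$, then $a_0-b_0\equiv|W|+1\pmod 2$. On the other hand, $\sum(\alpha_w-\beta_w)$ is within $\sum u_w+o(1)$ of an integer of parity $|W|$. Hence, up to $o(1)$,
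$$\lambda\ge4-2s\quad(\nu=0),\qquad \lambda\ge6-2s+2\Big(1-\sum u_w\Big)_+\quad(\nu=1).\tag{12}$$

Let $L=\operatorname{Po}(\lambda)+\sum_w\operatorname{Ber}(q_w)$, a sum of independent Poisson and Bernoulli variables. The series in (10) equals $e^{2x}\prod(1+\tau_w)^2\,\mathbb E\eta^L$.

Put $\Phi(j)=2\Lambda_0(\eta^j)$ and $c_j=\binom{2j}j4^{-j}$. For $t=2\cos\theta$ with $\theta$ uniform, we have $\Lambda_0(F)=\frac14\mathbb E[tF'(t)]$ and $\mathbb E\eta^j=c_j$. This gives
$$\Phi(0)=0,\qquad\Phi(j)=(j-1)c_{j-1}/4\quad(j\ge1).$$
The increments $\Delta_j=\Phi(j+1)-\Phi(j)$ are $\Delta_0=0$ and $\Delta_j=c_{j-1}/8$ for $j\ge1$. They decrease for $j\ge1$, and $\Delta_{j+1}\ge\Delta_j/2$ for all $j$. By (10) and (11),
$$H(G)/T\ge\tfrac12e^{2+\nu}\mathcal E-o(1),\qquad\mathcal E:=\Big(\prod\rho_w\Big)\mathbb E\Phi(L).\tag{13}$$

Change each $\alpha_w,\beta_w$ by $O(\log n/m)$, and then $\lambda$ by $o(1)$, so that $\alpha_w,\beta_w\in[0,1]$, $\tau_w\ge0$, and (12) holds exactly. This changes $\mathcal E$ by $o(1)$. Now $\alpha\beta\ge\tau$, and
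$$\tau\le u\le1,\qquad q\ge1-(1-u)^2\ge\tau,\qquad q\ge\frac{4\tau}{(1+\tau)^2},\qquad\rho\ge(4/e)^\tau.$$
The last inequality follows from concavity of $\log\rho$.

Define
$$f(\lambda)=\mathbb E\Phi(\operatorname{Po}(\lambda))=\tfrac\lambda4e^{-\lambda/2}I_1(\lambda/2),$$
$$g(\lambda)=\mathbb E\Phi(1+\operatorname{Po}(\lambda))=\tfrac\lambda8e^{-\lambda/2}(I_0+I_1)(\lambda/2).$$
Both functions are strictly increasing, and $g$ is concave. We have $h_0=e^2f(4)/2$ and $h_1=e^3g(6)/2$. Numerically,
$$f(3)>0.1642,\qquad f(4)<0.2153,\qquad g(2)>0.1684,\qquad g(6)<0.33.$$

**Lemma 6.** *We have $\mathcal E\ge f(4)$ if $\nu=0$, and $\mathcal E\ge g(6)$ if $\nu=1$. If equality holds up to $o(1)$, then $s\to0$ and $\lambda\to4+2\nu$. In that case there are $\nu$ indices with $q_w\to1$, and the other $q_w$ sum to $o(1)$.*

*Proof for $\nu=0$.* Suppose $\tau=\tau_w\le2/3$. We show that deleting $w$ and adding $2.05\tau$ to $\lambda$ does not increase $\mathcal E$. This operation preserves (12).

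Let $L'$ be $L$ without the summand for $w$. If $\Pr(L'=0)>0$, then
$$\frac{\Pr(L'=1)}{\Pr(L'=0)}=\lambda+\sum_{v\ne w}\frac{q_v}{1-q_v}\ge\lambda+2(s-\tau)\ge2.$$
So in all cases
$$\mathbb E(\Delta_{L'}-\Delta_{L'+1})\ge\Pr(L'=1)/16-\Pr(L'=0)/8\ge0.$$
Thus $\phi(j)=\mathbb E\Phi(L'+j)$ is concave and increasing. Since $\rho\ge1$ and $\rho q\ge4\tau e^{-\tau}\ge2.05\tau$,
$$\mathbb E\phi(\operatorname{Po}(2.05\tau))\le\phi(0)+2.05\tau\,(\phi(1)-\phi(0))\le\rho\,\mathbb E\phi(\operatorname{Ber}(q)),$$
as required.

Delete all such indices in turn. Each remaining index has $\rho q\ge\frac83e^{-2/3}>1.369$. There are three possibilities.

* If at least two remain, then $\mathcal E\ge1.369^2\,\Phi(2)>0.23$.
* If one remains, the Poisson mean is at least $2$, and $\mathcal E\ge1.369\,g(2)>0.23$.
* If none remains, then $\mathcal E\ge f(\lambda+2.05s)\ge f(4+0.05s)$, in terms of the original parameters.

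This proves the bound. Near equality forces $s\to0$ and $\lambda\to4$. It then forces $\sum q_w\to0$, because $g(4)>f(4)$.

*Proof for $\nu=1$.* First suppose $s\ge2$. Then $\mathbb EL\ge\lambda+s\ge\max(6-s,s)\ge3$. The function $\Phi-\frac18\mathbf 1_{\{0\}}$ is concave and increasing. Replacing a Bernoulli variable by a Poisson variable of the same mean cannot increase the expectation of a concave function. Hence
$$\mathcal E\ge(4/e)^2\big(f(3)-e^{-3}/8\big)>0.34.$$

Now suppose $s\le2$. Choose $0\le u'_w\le u_w$ with $\sum u'_w=\min(1,\sum u_w)$. Put
$$\lambda_0=2-2\sum u'_w,\qquad R=\operatorname{Po}(\lambda_0)+\sum\operatorname{Ber}\big(1-(1-u'_w)^2\big).$$
By (12), $L$ stochastically dominates $\operatorname{Po}(6-2s)+R$.

We claim that $\Pr(R=2)\ge2\Pr(R=0)$. We may assume all $u'_w<1$. The odds $o_w=(1-u'_w)^{-2}-1$ satisfy $o_w\ge2u'_w/(1-u'_w)\ge2u'_w$. Therefore
$$\frac{2\Pr(R=2)}{\Pr(R=0)}=\lambda_0\Big(\lambda_0+\sum o_w\Big)+\sum_wo_w\Big(\lambda_0+\sum_{v\ne w}o_v\Big)\ge2\lambda_0+4\sum u'_w=4.$$
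It follows that, for each $j\ge0$,
$$\mathbb E\Phi(j+R)-\Phi(j+1)\ge\Delta_{j+1}\Pr(R\ge2)-\Delta_j\Pr(R=0)\ge0.\tag{14}$$
So $\mathcal E\ge(4/e)^sg(6-2s)$. This function is log-concave on $[0,2]$, equals $g(6)$ at $0$, and exceeds $0.36$ at $2$. The bound follows.

Near equality forces $s\to0$. By (14) with $j=0$, it also forces $\Pr(R\ge2)\to0$, and hence $\Pr(R=0)\to0$. Since $\sum u'_w\le1$, some $u'_w\to1$, and so $q_w\to1$. Strict monotonicity of $\Phi$ on the positive integers then forces $\lambda\to6$ and $\sum_{v\ne w}q_v\to0$. ∎

**Proof of Theorem 2.** When $\chi=O(1)$, (13) and Lemma 6 give $H(G)\gtrsim T\asymp E/\sqrt n$. Proposition 4 covers all other sequences, and Dirac's theorem covers bounded $n$. If $\delta\ge(1/2+\varepsilon)n$, a two-clique partition is impossible, so $H(G)\gtrsim E$. ∎

## 6. The exact minimiser

Let $G$ minimise $H$ among $n$-vertex Dirac graphs. It suffices to show that every sequence of minimisers has a subsequence along which $G\cong G_n$.

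Since $H(G)\le(h_\nu+o(1))T$, Proposition 4 gives a two-clique partition with $\chi=O(1)$, and the equality case of Lemma 6 applies. Return all vertices of $W$ to their parts, except the one with $q_w\to1$ when $\nu=1$. The returned vertices meet $o(m)$ cross edges in total. Averaging degrees gives $|A|,|B|\ge m-o(1)$, so $|A|=|B|=m$. Thus $G$ is near-extremal.

### 6.1 Degrees

Let $\Gamma$ be the graph of cross edges and edges at $w$. Call a graph on $A$, $B$ (and $w$) *tight* if:

* $A$ and $B$ are cliques;
* every vertex of $A\cup B$ has $\Gamma$-degree $1+\nu$;
* $w$, if present, has $p$ neighbours in each part.

Tight graphs are Dirac graphs. We show that $G$ is tight.

Put $r=\sum_{v\in A\cup B}(\deg_\Gamma v-1-\nu)$. Put $d=\deg w-2p\ge-1$, or $d=0$ if $\nu=0$. Both are $o(m)$. The summand for $v$ is at least the number of its non-neighbours in its own part, so at most $\lfloor r/2\rfloor$ clique edges are missing. The degrees of $w$ into the two parts differ by at most $r$. In particular, $G$ is tight if $r=d=0$.

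Fill in the cliques. We can then reach a tight graph $G'$ by $O(r+|d|)$ changes to $\Gamma$, as follows.

1. Delete edges until no prescribed degree is exceeded.
2. Supply any missing edges at $w$, deleting a cross edge at the new neighbour when necessary.
3. The total deficiencies in $A$ and $B$ are now equal. For deficient $a\in A$ and $b\in B$, replace a cross edge $a'b'$ far from them in the cross graph by $ab'$ and $a'b$. Repeat.

All intermediate graphs are near-extremal. The graph $G$ has $(r-d)/2$ more cross edges than $G'$, and $d$ more edges at $w$. By Lemma 5,
$$\frac{H(G)-H(G')}{T/m}\ge\kappa_\nu\frac{r-d}2+2h_\nu d-2h_\nu\Big\lfloor\frac r2\Big\rfloor-o(r+|d|).$$
For $d\ge0$, the main term is at least $(\kappa_\nu-2h_\nu)r/2+(4h_\nu-\kappa_\nu)d/2$. For $d=-1$, the number $r$ is odd and the main term equals $(\kappa_\nu-2h_\nu)(r+1)/2$. In both cases it is $\gtrsim r+|d|$, so minimality forces $r=d=0$.

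This proves Theorem 1 for even $n$.

### 6.2 A transfer matrix for odd $n$

Let $n$ be odd. The cross edges of a tight graph form even cycles and paths, and the ends of the paths are the neighbours of $w$.

Give $A$, $w$ and $B$ heights $0$, $\frac12$ and $1$. Give an arc of $\Gamma$ weight $z\zeta^h$, where $h$ is its change in height. Let $Z(z,\zeta)$ be the total weight of all admissible $S\subseteq\Gamma$, with each component oriented as a directed path. With $t=\zeta+\zeta^{-1}$, the orientations of a bridge contribute $t$, and those of any other component contribute $2$.

Set $\Lambda_0(\zeta^j)=|j|/4$ for even $j$, and $\Lambda_0(\zeta^j)=0$ for odd $j$. This extends our earlier definition, since $\sum_j|j|\binom{2k}{k+j}=k\binom{2k}k$. In (8) we now have $|a-b|\le1$. Hence the number of Hamilton cycles is exactly $\Lambda(Z)$, where
$$\Lambda(z^s\zeta^j)=\gamma_s\Lambda_0(\zeta^j),\qquad\gamma_s=\big(\lfloor\tfrac{n-s}2\rfloor-1\big)!\,\big(\lceil\tfrac{n-s}2\rceil-1\big)!.$$
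Only $s\le1.6m$ occurs, and in this range $\gamma_{s+1}\asymp\gamma_s/m$. Also $\gamma_s\sim Tm^{-s}$ for $s\le\log n$.

Each edge has state $0$ (unused), $+$ (rising) or $-$ (falling). Two edges meeting outside $w$ cannot have the same nonzero state. In this order of states, put
$$M=\begin{pmatrix}1&1&1\\1&0&1\\1&1&0\end{pmatrix},\qquad D=\operatorname{diag}(1,z\zeta,z/\zeta),\qquad Y_\ell=\operatorname{tr}(MD)^\ell .$$

A cycle of length $\ell$ contributes the factor $Y_\ell-2z^\ell$. A path with $\ell$ edges, whose two edges to $w$ have states $i,j$, contributes $((MD)^\ell M)_{ij}$ times the weights of those arcs. From its total we subtract $2z^{\ell+2}$ for the two directed cycles through $w$. Overall, exactly one arc must enter $w$ and exactly one must leave it.

### 6.3 Every path is a single edge

Suppose some path is longer. Then there are cross edges $ab'$ and $a'b$, with $a,a'\in A$, such that $a,b\in N(w)$ and $a',b'\notin N(w)$. Choose a cross edge $a''b''$ far from them in the cross graph and not contained in $N(w)$. Replace these three edges by $ab$, $a'b''$ and $a''b'$.

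The new graph $G'$ is tight. Only $O(1)$ components of the cross graph change. None of them is a single edge before the switch, and exactly one is afterwards.

Let $|\zeta|=1$ and $z=y/m$, where $y$ is complex and $|y|\le\log n$. The matrix $MD$ has a simple eigenvalue $\mu=1+tz+O(z^2)$. Its eigenvector $v=\mathbf 1+O(z)$ can be normalised by $v^{\mathsf T}Dv=1$. The spectral projection is $vv^{\mathsf T}D$, and the complementary part of $MD$ has norm $O(|z|)$. So for $\ell\ge1$,
$$(MD)^\ell M=\mu^{\ell+1}vv^{\mathsf T}+E_\ell,$$
where $E_\ell$ is symmetric, $\|E_\ell\|\le(C|z|)^\ell$, and $v^{\mathsf T}DE_\ell=0$. The last equation gives an extra factor $O(z)$ for each index of $E_\ell$ equal to $0$.

Evaluate the case $\ell=1$ on the vectors $e_\pm-e_0$, and then use $v^{\mathsf T}DE_1=0$. This gives
$$E_1(\pm,\pm)=z\zeta^{\pm1}+O(z^2),\qquad E_1(+,-)=O(z^2),$$
$$E_1(0,\pm)=-z^2\zeta^{\pm2}+O(z^3),\qquad E_1(0,0)=z^3(\zeta^3+\zeta^{-3})+O(z^4).$$

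The main terms are $\mu^{\ell+1}vv^{\mathsf T}$ for a path and $\mu^\ell$ for a cycle. Their combined contribution depends only on the number of vertices and the number of path ends in each part, so the switch preserves it. For cycles and for paths with $\ell\ge2$, the corrections are $O(z^4)$, including the weights of arcs at $w$.

For the new single edge, the leading corrections are as follows.

| Arcs used at $w$ | Correction |
|---|---|
| none | $z^3(\zeta^3+\zeta^{-3})$ |
| one | $-2z^3(\zeta^{5/2}+\zeta^{-5/2})$ |
| two | $z^3(\zeta^2+\zeta^{-2}-2)$ |

There are $3m/2+O(1)$ cross edges. So when the rest of the graph supplies the other $j$ arcs at $w$, it contributes
$$\big(\tfrac y2(\zeta^{1/2}+\zeta^{-1/2})\big)^je^{3yt/2}+O(e^{C|y|}/m).$$
Consequently
$$Z_{G'}-Z_G=m^{-3}\big(Q(y,\zeta)e^{3yt/2}+O(e^{C|y|}/m)\big),$$
where $Q$ is a fixed polynomial in $y,\zeta^{\pm1}$. Adding the three contributions at $y=1$ gives
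$$Q(1,\zeta)=\tfrac14(t^3-3t)(t-2)-2.$$

Now apply $\Lambda$. As in Lemma 5, terms of degree $s>\log n$ contribute at most $T\sum_{s>\log n}C^s/s!=o(Tm^{-3})$. For $1\le s\le\log n$, Cauchy's estimate on $|y|=s$ bounds the coefficients of $y^s$ in the bracketed error by $(C/s)^s/m$, and only $O(s)$ powers of $\zeta$, with exponents $O(s)$, occur. So the error is negligible. By (9),
$$\frac{H(G')-H(G)}{Tm^{-3}}\longrightarrow\Lambda_0\big(Q(1,\zeta)e^{3t/2}\big)=\tfrac12I_0(3)-\tfrac{25}{12}I_1(3)<-5 .$$
This contradicts minimality.

### 6.4 There is only one cycle

Suppose the cross graph has two cycles, of even lengths $\ell\le\ell'$. Put $c=\ell'-\ell$. Merge them into one cycle to obtain $G'$. Then
$$Z_G-Z_{G'}=R\,\big(Y_\ell Y_{\ell'}-Y_{\ell+\ell'}-2z^\ell Y_{\ell'}-2z^{\ell'}Y_\ell+6z^{\ell+\ell'}\big),\tag{15}$$
where $R$ is the contribution of the rest of $\Gamma$. It has nonnegative coefficients and contains the term $2p(p-1)z^2$.

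Let $K_\ell=z^{2\ell}Y_{-\ell}$. Since $\det(MD)=z^2$, expansion in the three eigenvalues gives
$$Y_\ell Y_{\ell'}-Y_{\ell+\ell'}=K_\ell Y_c-z^{2\ell}Y_{c-\ell}.\tag{16}$$
If $c<\ell$, the subtracted term is $z^{2c}K_{\ell-c}$. If $c=0$, the right side is $2K_\ell$.

Conjugating $-M^{-1}$ by $\operatorname{diag}(-1,1,1)$ gives
$$\begin{pmatrix}1&1&1\\1&1&0\\1&0&1\end{pmatrix}.$$
So for even $\ell$, the polynomial $K_\ell$ counts cyclic words of length $\ell$ in $0,+,-$ with no $+$ next to a $-$. The letter $0$ has weight $z^2$, and the other two have weights $z\zeta^{\mp1}$. Hence $K_\ell$ has nonnegative coefficients and lowest term $z^\ell(\zeta^\ell+\zeta^{-\ell})$. Its coefficients at $z^{\ell+i}$ sum to at most $2^{i+1}\binom\ell i$.

Say that a polynomial has *order* $k$ if it is divisible by $z^k$ and the absolute values of its coefficients at $z^{k+i}$ sum to $O((Cm)^i/i!)$. Orders add under multiplication. For $j\ge0$ even, $R$ and $Y_j$ have order $0$, and $K_j$ has order $j$. All exponents of $\zeta$ here are $O(m)$, so a term of order at least $\ell+2$ has $\Lambda$-value $O(m\gamma_{\ell+2})=o(\gamma_\ell)$.

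Put $Y=Y_c$ if $c>0$, and $Y=1$ if $c=0$. By (15) and (16), up to $o(\gamma_\ell)$, the difference $H(G)-H(G')$ equals
$$\Lambda(RK_\ell Y)-2\Lambda(z^\ell RY_{\ell'})\tag{17}$$
if $c>0$, and twice this if $c=0$. We show that (17) is $\gtrsim\gamma_\ell$. Passing to a subsequence, there are two cases.

*Case 1: $\ell\to\infty$.* The functional $\Lambda$ is nonnegative on monomials. Keeping only lowest terms gives
$$\Lambda(RK_\ell Y)\ge p(p-1)\,\ell\,\gamma_{\ell+2}\gtrsim\ell\gamma_\ell.$$
In $z^\ell RY_{\ell'}$, the exponents of $\zeta$ at $z^{\ell+i}$ are at most $i$ in absolute value. So its $\Lambda$-value is $O(\gamma_\ell)$, and the first term of (17) dominates.

*Case 2: $\ell$ is fixed.* The count in Lemma 5 shows that (17), divided by $\gamma_\ell$, tends to
$$\Lambda_0\big((\zeta^\ell+\zeta^{-\ell}-2)\,\eta e^{3t/2}\big).$$
The series $\eta e^{3t/2}$ has positive coefficients in $\zeta$. Also $|j+\ell|+|j-\ell|-2|j|\ge0$, with strict inequality at $j=0$. So the limit is positive.

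In both cases $H(G')<H(G)$, a contradiction. The cross graph therefore consists of a perfect matching on $N(w)$ and one cycle. Hence $G\cong G_n$, which proves Theorem 1. ∎
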